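# Nonlinear stability of the Kerr wave map for all $|a|\le M$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ionescu and Klainerman conjectured that the Ernst potential of every subextremal Kerr black hole is asymptotically stable as an axisymmetric wave map into the hyperbolic plane. Stogin proved this for $|a|\ll M$. We prove the conjecture in the full range $|a|<M$. We also prove global existence and decay on extremal Kerr, with a smallness threshold and decay estimates that are uniform in $|a|\le M$. Finally, we show that convergence in $C^1$ up to the horizon holds for $|a|<M$ and fails for $|a|=M$.

## 1. Introduction

Normalize $M=1$. Let $g$ be the Kerr metric with $|a|\le1$, in Boyer–Lindquist coordinates $(t,r,\theta,\varphi)$, and put
$$\Delta=r^2-2r+a^2,\qquad q^2=r^2+a^2\cos^2\theta,\qquad r_+=1+\sqrt{1-a^2},\qquad T=\partial_t .$$
In axial symmetry, the dynamical part of the vacuum equations is the wave map system
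$$X\Box_gX=g^{-1}(dX,dX)-g^{-1}(dY,dY),\qquad X\Box_gY=2g^{-1}(dX,dY).\tag{1.1}$$
Following [IK], we study (1.1) with $g$ fixed. A stationary solution is the Ernst potential
$$A=\frac{(r^2+a^2)^2-a^2\Delta\sin^2\theta}{q^2}\sin^2\theta,\qquad B=-2a(3\cos\theta-\cos^3\theta)-\frac{2a^3\sin^4\theta\cos\theta}{q^2}.$$
Write
$$X=Ae^\phi,\qquad Y=B+A\psi,\qquad \xi=(\phi,\psi).$$
As in [IK], $\xi$ is *admissible* if it is smooth and axisymmetric and $\psi$ vanishes on the axis. Smooth axisymmetric functions on $S^2$ are smooth functions of $\cos\theta$. Hence an axisymmetric $\xi$ is admissible exactly when $\Xi=(\phi,e^{2\mathrm i\varphi}\psi)$ is smooth.

**Conjecture** [IK]. For every $|a|<1$, the map $(A,B)$ is future asymptotically stable in $r\ge r_+$ under small admissible perturbations.

### Previous results

Ionescu and Klainerman found a positive conserved energy for the linearized system for all $|a|\le1$, and proved a Morawetz estimate for $|a|\ll1$. Stogin [St] proved the conjecture for $|a|\ll1$. To my knowledge these are the best previous results. The linearized system is coupled and singular on the axis, and both works treat the coupling as a small error.

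Nonlinear wave equations near the zero solution on subextremal Kerr are treated in [DHRT, H2]. Subextremal Kerr is now known to be stable for the Einstein equations, by Hintz [H1] and by Szeftel [Sz], the latter building on work with Klainerman, Giorgi and Ma. Those theorems concern a different system, in which the metric evolves, and they exclude $|a|=1$.

On extremal Kerr, decay of axisymmetric *linear* scalar waves is due to Aretakis [A1]; see also [GW]. Aretakis also found the horizon instability [A2], and finite-time blow-up for some nonlinearities [A3]. Nonlinear global existence is known on extremal Reissner–Nordström [AAG2, AU], and linear decay is known on slowly rotating extremal Kerr–Newman [FGW]. I know of no earlier global existence theorem for wave maps or null-form equations on extremal Kerr.

### The result

Section 2 defines two time functions whose level sets are spacelike and cross the future horizon. The first, $t_*$, equals $t$ for large $r$. The second, $\tau$, equals $t_*$ near the horizon and is a retarded time for large $r$. The size $\varepsilon$ of data on $\{t_*=0\}$ is defined by
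$$\varepsilon^2=\sum_{l\le1,\ j+k+l\le35}\int_{r_+}^\infty\|T^l\partial_r^j\Xi\|_{H^k(S^2)}^2\,r^5dr .$$
Here and in the theorem, $\partial_r$ is taken at fixed $t_*$.

**Theorem 1.** *Fix $0<\delta\le1/20$. There are $\varepsilon_0,C>0$, depending only on $\delta$, such that the following holds for every $|a|\le1$. Admissible data of size $\varepsilon\le\varepsilon_0$ have a unique smooth admissible solution of (1.1) on $\{t_*\ge0,\ r\ge r_+\}$. Moreover:*

**(i)** *Uniformly in $a$,*
$$|\xi|+|T\xi|+|\partial_\theta\xi|\le C\varepsilon\,r^{-1}\langle\tau\rangle^{-1/2+2\delta}.$$

**(ii)** *If $|a|<1$, then on all of $r\ge r_+$,*
$$|\xi|+|T\xi|+|\partial_\theta\xi|+|\partial_r\xi|\le C_a\,\varepsilon\,(1+t_*)^{-1+2\delta}.$$
*For each $c>0$, this bound holds on $r\ge r_++c$ for all $|a|\le1$, with a constant independent of $a$.*

**(iii)** *If $|a|=1$, there is a nonzero bounded linear functional $H_0$ of the data such that, on the horizon,*
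$$\liminf_{\tau\to\infty}\ \sup_{S^2}|\partial_r\xi|\ge|H_0|-C\varepsilon^2 .$$

Part (ii) proves the conjecture. By (iii), if $|a|=1$ then small nonzero multiples of any data outside a hyperplane do not converge in $C^1$ on the horizon. The data norm is stronger than the one in [St] and has not been optimized. No claim is made about the full Einstein equations.

### Method

There are three main steps.

1. In the variable $\Xi$, the whole nonlinear system is smooth across the axis.
2. Multipliers give all the estimates up to a compact error. We remove this error by compactness in the pair ($a$, frequency), including the point $|a|=1$, frequency zero. The positivity found in [IK] replaces smallness of the coupling.
3. A single weight $R$ treats null infinity and the horizon, whether or not the horizon is degenerate.

The weighted hierarchy follows [DR] and its horizon version [AAG1]. The compactness step is the classical limiting absorption argument. The use of dyadic time slabs follows [DHRT]. From [AU] I take the idea of closing the nonlinear estimates with weights $p<2$ and $L^2L^\infty$ bounds, without commuting with transversal derivatives.

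We use standard elliptic estimates, the standard local theory of semilinear wave equations, and Aronszajn's theorem [Ar] in this form: on a connected manifold, a solution of a second-order elliptic system with smooth coefficients and real scalar principal part vanishes identically if it vanishes on a nonempty open set.

Implicit constants are independent of $a$, except in the proof of Lemma 5.

## 2. Geometry

Define
$$\varrho^4=(r^2+a^2)^2-2\Delta,\quad w=\frac{\Delta}{\varrho^4},\quad R=w^{-1/2},\quad m=2-a^2\sin^2\theta\in[1,2],\quad \mu=1+mw .$$
Define $x$ and $y$ by $dx=\varrho^2dr/\Delta$ and $dy=w\,dx=dr/\varrho^2$, both vanishing at the maximum of $w$. Then $x$ ranges over $\mathbb R$, and $r\in[r_+,\infty]$ corresponds to a compact interval $y\in[y_-,y_+]$. Put
$$\lambda=(w_y^2+w)^{1/2},\qquad \hat x=\min(|x|,1).$$
On functions of $r$, a prime denotes $d/dx$.

**Lemma 2.** *We have $w\le1/6$. The function $w_y$ has the sign of $-x$, and $|w_y|\approx\hat x\lambda$. Moreover*
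$$R^{-1}\le\lambda\lesssim1,\qquad \lambda\gtrsim\langle x\rangle^{-1},\qquad R\gtrsim\langle x\rangle,\qquad |R'|\approx\lambda R\ \text{ for }|x|\ge1 .$$
*On bounded sets of $x$ we have $w\approx1$.*

*Proof.* Let $v=\Delta/(r^2+a^2)^2=z^{-1}-2rz^{-2}$, where $z=r^2+a^2$. Then $v\le1/(8r)\le1/8$, so $w=v/(1-2v)\le1/6$. Differentiation gives $w_y\approx-r^{-4}c(r)$, with
$$c(r)=r^3-3r^2+a^2r+a^2=(r-1)(r^2-2r-1)-(1-a^2)(r+1).$$
On $[r_+,9/4]$ we have $-c\ge\frac7{16}(r-1)\ge\frac7{16}\sqrt\Delta$. For $r\ge4$ we have $c\ge r^3/4$. In both regions $|w_y|\gtrsim\sqrt w$. On $[9/4,4]$ we have $dc/dr\approx1$, and $c$ has one zero, which lies in $[1+\sqrt2,3]$. This proves the claims about $w_y$.

The rest follows from $R'=-\frac12Rw_y$ and $|\lambda'|=w|\lambda_y|\lesssim\lambda^2$. ∎

On axisymmetric functions, $\Box:=wq^2\Box_g$ and the corresponding inverse metric are
$$\Box f=-\mu T^2f+\varrho^{-2}(\varrho^2f_x)_x+w\Delta_{S^2}f,\qquad df\cdot df=-\mu(Tf)^2+f_x^2+wf_\theta^2 .\tag{2.1}$$

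Fix a smooth even function $h$ with $h=0$ on $[-1,1]$, $0\le h'\le1$ for $x\ge0$, and $h'=1$ for $x\ge2$. Set
$$\tau=t-h(x),\qquad t_*=\tau\ \ (x\le0),\qquad t_*=t\ \ (x\ge0).$$
By (2.1), their level sets are spacelike. Near the horizon they differ from ingoing Kerr time by a smooth function of $r$.

We write $u_x$ for the derivative at fixed $t$, and
$$u'=u_x+h'Tu=w\,\partial_yu$$
for the derivative at fixed $\tau$. In the two *ends* $|x|\ge2$, put
$$Lu=Tu+(\operatorname{sgn}x)u_x=(\operatorname{sgn}x)u',\qquad \underline Lu=Tu-(\operatorname{sgn}x)u_x,\qquad s=t+h(x).$$
There $\underline Ls=0$, $\underline L\tau=2$, $\underline LR<0$, and $d\tau\,dx=\frac12d\tau\,ds$.

## 3. Removing the axis singularity

Let $\mathcal H\subset L^2(S^2;\mathbb C^2)$ consist of the functions $(f_1(\theta),e^{2\mathrm i\varphi}f_2(\theta))$. Let $\mathcal H_{\mathbb R}$ be the subset with $f_1,f_2$ real. We write $\|\cdot\|$ for the $L^2(S^2)$ norm and $\langle\cdot,\cdot\rangle$ for the real part of the inner product. Let $\Omega$ denote the three rotation fields, and set
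$$\mathbf u=(u,Tu,u_x,\Omega u),\qquad V=\frac{\varrho''}{w\varrho}=\varrho^{-1}\partial_y(w\varrho_y).$$

In this section, *smooth coefficients* are smooth on $[y_-,y_+]\times S^2$, uniformly in $a$, and depend continuously on $a$. The function $V$ is such a coefficient. It vanishes at $y_+$ and equals $w_y\varrho_y/\varrho\ge0$ at $y_-$. Since $w\lesssim\langle x\rangle^{-2}$,
$$V\ge-C\langle x\rangle^{-1}.\tag{3.1}$$

**Proposition 3.** *There is a smooth unitary matrix $U$, preserving $\mathcal H_{\mathbb R}$, such that for admissible $\xi$ the system (1.1) is equivalent to*
$$Pu:=\mu T^2u-u_{xx}+w\mathcal Lu=N(u),\qquad u=\varrho\,U\Xi .$$
*Here $\mathcal L=-\Delta_{S^2}+\mathcal L_1$, where $\mathcal L_1$ is a first-order operator on $S^2$ with smooth coefficients. On smooth elements of $\mathcal H$, the operator $\mathcal L$ is symmetric and $\mathcal L\ge V$. The nonlinearity has the form*
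$$N(u)=\Gamma(u)[u_x,u_x]-\Gamma(u)[Tu,Tu]+w\,Q(u)[\mathbf u,\mathbf u],\tag{3.2}$$
*where $\Gamma,Q$ are symmetric real-bilinear forms with smooth coefficients, depending smoothly on $u$. The equation preserves $\mathcal H_{\mathbb R}$.*

*Proof.* Put $\alpha=dA/A$, $\beta=dB/A$ and $\eta=d\psi+\alpha\psi$. Since $(A,B)$ solves (1.1), the system becomes
$$\Box\phi=\beta\cdot\beta-e^{-2\phi}(\beta+\eta)\cdot(\beta+\eta),\qquad \Box\psi=(\alpha\cdot\alpha+\beta\cdot\beta)\psi+2\,d\phi\cdot(\beta+\eta).$$
Let $J(\phi,\psi)=(\psi,-\phi)$ and $D=\partial_x+\beta_xJ$. The equation for $B$ says $wq^2\operatorname{div}_g\beta=\alpha\cdot\beta$. Using this, the system reads
$$-\mu T^2\xi+\varrho^{-2}D(\varrho^2D\xi)-w\mathcal A\xi=(n_1,n_2).\tag{3.3}$$
Here $\mathcal A$ is the symmetric angular operator with the nonnegative quadratic form
$$\int_{S^2}|\xi_\theta+\beta_\theta J\xi|^2+|\beta_\theta\phi-\alpha_\theta\psi|^2+w|\beta_y\phi-\alpha_y\psi|^2 ,$$
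as in the Lagrangian of [IK], and
$$n_1=-(e^{-2\phi}-1+2\phi)\,\beta\cdot\beta-2(e^{-2\phi}-1)\,\beta\cdot\eta-e^{-2\phi}\eta\cdot\eta,\qquad n_2=2\,d\phi\cdot\eta .$$

Let $\mathcal S$ be the class of smooth functions of $(a,1/r,\cos\theta)$ for $r_+\le r\le\infty$. The formulas for $A,B$ give $\log(A/\varrho^2\sin^2\theta)\in\mathcal S$ and
$$\alpha_\theta\in2\cot\theta+\sin\theta\,\mathcal S,\qquad \alpha_y\in\varrho\,\mathcal S,\qquad \beta_\theta\in\sin\theta\,\mathcal S,\qquad \beta_y\in\sin^2\theta\,\mathcal S .$$
It follows that $w\alpha_y^2\in\mathcal S$ and $(\partial_\theta+\cot\theta-\alpha_\theta)\beta_\theta\in\sin^2\theta\,\mathcal S$. Therefore, with $c_j\in\mathcal S$,
$$-\mathcal A\xi=\begin{pmatrix}\Delta_{S^2}\phi+2\beta_\theta\eta_\theta+c_1\phi+c_2\sin^2\theta\,\psi\\ (\Delta_{S^2}-4\sin^{-2}\theta)\psi-2\beta_\theta\phi_\theta+c_3\psi+c_4\sin^2\theta\,\phi\end{pmatrix}.$$

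Put $\Psi=e^{2\mathrm i\varphi}\psi$. The functions $e^{\pm\mathrm i\varphi}\sin\theta$ and the vector fields $\Omega_\pm=e^{\pm\mathrm i\varphi}(\partial_\theta\pm\mathrm i\cot\theta\,\partial_\varphi)$ are smooth on $S^2$. We have
$$\begin{gathered}e^{\mathrm i\varphi}\phi_\theta=\Omega_+\phi,\qquad e^{\mathrm i\varphi}\eta_\theta=\Omega_-\Psi+e^{-\mathrm i\varphi}(\alpha_\theta-2\cot\theta)\Psi,\\ e^{2\mathrm i\varphi}(\Delta_{S^2}-4\sin^{-2}\theta)\psi=\Delta_{S^2}\Psi .\end{gathered}\tag{3.4}$$
Thus, in the variable $\Xi$, the operator $\mathcal A$ becomes an operator $\tilde{\mathcal A}$ equal to $-\Delta_{S^2}$ plus smooth terms of order at most one.

Let $\gamma=\int_{y_+}^y\beta_y\,dy\in\sin^2\theta\,\mathcal S$, so that $D=e^{-\gamma J}\partial_xe^{\gamma J}$. In the variable $\Xi$, the matrix $e^{\gamma J}$ becomes the smooth matrix
$$U=\begin{pmatrix}\cos\gamma&e^{-2\mathrm i\varphi}\sin\gamma\\-e^{2\mathrm i\varphi}\sin\gamma&\cos\gamma\end{pmatrix}.$$
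Then (3.3) becomes $Pu=N$, with $\mathcal L=U\tilde{\mathcal A}U^{-1}+V$ and $N=-\varrho\,U(n_1,e^{2\mathrm i\varphi}n_2)$.

The angular products in $N$ are smooth expressions in $\Xi$ by (3.4), because
$$\eta_\theta^2=|e^{\mathrm i\varphi}\eta_\theta|^2,\qquad \beta_\theta\eta_\theta=(e^{-\mathrm i\varphi}\beta_\theta)(e^{\mathrm i\varphi}\eta_\theta),\qquad e^{2\mathrm i\varphi}\phi_\theta\eta_\theta=(\Omega_+\phi)(e^{\mathrm i\varphi}\eta_\theta).$$
Each carries a factor $w$ by (2.1). For the other components, $\beta_t=0$, $\beta_x=w\beta_y$, and
$$(T\phi,e^{2\mathrm i\varphi}\eta_t)=\varrho^{-1}U^{-1}Tu,\qquad(\phi_x,e^{2\mathrm i\varphi}\eta_x)=\varrho^{-1}U^{-1}u_x+w\,\mathcal Cu$$
with $\mathcal C$ smooth. Since $\varrho^{-1}$ and $\varrho w$ are smooth, (3.2) follows.

For general $\mathbb C^2$-valued $u$, use $\operatorname{Re}\phi$ in the exponentials. The space $\mathcal H_{\mathbb R}$ is the fixed set of the $O(2)$ action generated by $u\mapsto\operatorname{diag}(1,e^{-2\mathrm ic})u(\varphi+c)$ and $u\mapsto\overline{u(-\varphi)}$. Averaging the equation over this action preserves its form and its restriction to $\mathcal H_{\mathbb R}$, and makes it equivariant. ∎

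In the coordinates $(\tau,x)$,
$$Pu=(\mu-h'^2)T^2u+2h'Tu'+h''Tu-u''+w\mathcal Lu.\tag{3.5}$$
In the ends,
$$P=L\underline L+w(mT^2+\mathcal L),\qquad N=-\Gamma[Lu,\underline Lu]+wQ[\mathbf u,\mathbf u].\tag{3.6}$$
So, after division by $w$, the equation is a smooth semilinear wave equation on the closed slab $\mathbb R_\tau\times[y_-,y_+]\times S^2$. Both boundaries are null, and no future-directed causal curve enters through them. By extension across the boundaries, the standard local theory applies. A smooth solution continues as long as $u,Tu,\partial_yu,\Omega u$ stay bounded.

We call a function *regular* if it is $\mathcal H$-valued, smooth up to $y=y_\pm$, and zero for $\tau\ll0$.

Write $\ell[f]=\langle\mathcal Lf,f\rangle$ and $\ell_y[f]=\langle(\partial_y\mathcal L)f,f\rangle$. Then
$$\ell\ge V\|f\|^2,\qquad \ell\ge\tfrac12\|f\|_{H^1}^2-C\|f\|^2,\qquad|\ell_y|\lesssim\|f\|_{H^1}\|f\|.\tag{3.7}$$

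**Lemma 4.** *If $f:[y_-,y_+]\to\mathcal H\cap H^1$ is Lipschitz, then*
$$\int(\|f'\|^2+w\ell[f])\,dx\approx\int(\|f'\|^2+w\|f\|_{H^1}^2)\,dx .$$

*Proof.* We have $\varrho'/\varrho\to0$ at both ends and $\Delta\ge(r-r_+)^2$. By Hardy's inequality, the left side is at least
$$\int\Big(\|f'\|^2+\frac{\varrho''}\varrho\|f\|^2\Big)dx=\int\Delta\|\partial_r(f/\varrho)\|^2dr\ge\frac14\int\|f/\varrho\|^2dr=\frac14\int w\|f\|^2dx .$$
Combine this with the second inequality in (3.7). ∎

## 4. Fixed frequencies

Let $P_\omega$ be (3.5) with $T$ replaced by $\mathrm i\omega$.

**Lemma 5.** *Let $|a|\le1$ and $\omega\in\mathbb R$. Suppose $f$ is smooth on $\mathbb R\times S^2$ and $\mathcal H$-valued, $P_\omega f=0$, and $\int\langle x\rangle^{-1}\|f'\|^2dx<\infty$. Then $f=0$.*

*Proof.* **The case $\omega=0$.** By Cauchy–Schwarz, $\|f\|=o(|x|)$. Put $v=f/\varrho$ and $z=-\int_x^\infty\varrho^{-2}dx\in(-\infty,0)$. The equation is $v_{zz}=\varrho^4w(\mathcal L-V)v$. Hence $\langle v_{zz},v\rangle\ge0$, and $\|v\|$ is convex in $z$. It tends to $0$ as $z\to0$ and is $o(|z|)$ as $z\to-\infty$. So it vanishes.

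**The case $\omega\ne0$.** The function $v=e^{-\mathrm i\omega h}f$ solves
$$v''+\omega^2v=Wv,\qquad W=w(\mathcal L-\omega^2m).$$
Since $W$ is symmetric, $\operatorname{Im}\int_{S^2}v'\cdot\bar v$ is constant. Choose $x_n^\pm\to\pm\infty$ with $\|f'(x_n^\pm)\|\to0$. At $x_n^\pm$ the constant equals $\mp\omega\|v\|^2+o(\|v\|)$. Comparing the two signs gives
$$\|v(x_n^+)\|+\|v'(x_n^+)\|\to0.\tag{4.1}$$

We now follow Kato's argument [K]. As $r\to\infty$, we have $x=r+2\log r+O(1)$ and $w_y=-2/r+O(r^{-2})$. Hence $(x^2w)'\sim-4x^{-2}\log x$. Also
$$(x^2W)'=(x^2w)'(\mathcal L-\omega^2m)+x^2w^2\partial_y\mathcal L .$$
By (3.7), for large $x$ we get the form inequalities $(x^2W)'\le C$ and $W\ge-Cx^{-2}$.

Let $K_0=\|v'\|^2+\omega^2\|v\|^2-\langle Wv,v\rangle$, so that $K_0'=-\langle W'v,v\rangle$. With $C_1=(C+1)/\omega^2$,
$$K_0'+C_1x^{-2}K_0\ge(2x^{-1}-C_1x^{-2})\langle Wv,v\rangle+x^{-2}\|v\|^2\ge0$$
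for large $x$. Thus $e^{-C_1/x}K_0$ is nondecreasing. By (4.1), $K_0\le0$ for all large $x$.

For $j\ge1$ put $v_j=x^jv$ and
$$K_j=\|v_j'\|^2+\Big(\omega^2-\frac1x+\frac{j(j+1)}{x^2}\Big)\|v_j\|^2-\langle Wv_j,v_j\rangle .$$
The equation gives
$$(x^2K_j)'=(4j+2)x\|v_j'\|^2+(2\omega^2x-1)\|v_j\|^2-2x\langle v_j,v_j'\rangle-\langle(x^2W)'v_j,v_j\rangle .$$
This is nonnegative for $j\ge j_0$ and $x\ge x_0$, where $x_0$ is independent of $j$.

Suppose $v(x_1)\ne0$ for some $x_1\ge x_0$. For large $j$ we have $K_j(x_1)>0$, so $K_j>0$ for $x\ge x_1$. But
$$x^{-2j}K_j=K_0+\frac jx(\|v\|^2)'+\Big(\frac{j(2j+1)}{x^2}-\frac1x\Big)\|v\|^2 .$$
Therefore $\|v\|$ is eventually strictly increasing, contradicting (4.1). So $v=0$ for $x\ge x_0$, and unique continuation gives $v\equiv0$. ∎

From now on $p\in\{\delta,1,2-\delta\}$. Define
$$\mathcal M_p[u]=\int R^p\lambda\Big(\|u'\|^2+w\|u\|^2+\hat x^2w\big(\|Tu\|^2+\|u\|_{H^1}^2\big)\Big)dx,$$
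and define $\mathcal M_{p,\omega}$ by replacing $T$ with $\mathrm i\omega$.

**Lemma 6.** *Given $x_0,\nu>0$, there is $n$ such that for all $|a|\le1$, all $\omega\in\mathbb R$ and all smooth $\mathcal H$-valued $f$,*
$$\int_{|x|\le x_0}\|f\|^2dx\le\nu\,\mathcal M_{p,\omega}[f]+n\int_{|x|\le n}\|P_\omega f\|^2dx .$$

*Proof.* Otherwise there are $a_n,\omega_n,f_n$ for which the left side equals $1$, while $\mathcal M_{p,\omega_n}[f_n]\le1/\nu$ and $\int_{|x|\le n}\|P_{\omega_n}f_n\|^2\le1/n$.

The bounds on $f_n$ and $f_n'$ make $\|f_n(x)\|$ bounded on $|x|\le x_0$. Splitting the integral at $|x|=c$ gives $1\lesssim c+c^{-2}\omega_n^{-2}$ for every $0<c<1$. So $\omega_n$ is bounded, and we may assume $(a_n,\omega_n)\to(a,\omega)$.

The coefficients of $P_{\omega_n}$ converge in $C^\infty_{\rm loc}(\mathbb R\times S^2)$, and $f_n$ is bounded in $L^2_{\rm loc}$. By interior elliptic estimates, a subsequence converges in $H^1_{\rm loc}$ to a smooth $f\ne0$ with $P_\omega f=0$. Fatou's lemma gives $\int\lambda\|f'\|^2<\infty$. Since $\lambda\gtrsim\langle x\rangle^{-1}$, this contradicts Lemma 5. ∎

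## 5. Linear estimates

Let $u$ be regular, $F=Pu$ and $I=[\tau_1,\tau_2]$. Unless indicated otherwise, double integrals are over $I\times\mathbb R$ with measure $d\tau\,dx$. Define
$$e[u]=\|u'\|^2+w\|Tu\|^2+w\|u\|_{H^1}^2,\qquad\mathcal E_p=\int(e+R^p\|u'\|^2)\,dx,\qquad\mathcal J=\sup_s\int\|\underline Lu\|^2d\tau .$$
The last integral runs over the segments $\{s=\text{const},\ |x|\ge2,\ \tau\in I\}$. We also use $\mathcal E_0$, given by the same formula.

**Proposition 7.** *We have $\mathcal Q[u]\lesssim\mathcal D[u]$, where*
$$\mathcal Q[u]=\sup_I\mathcal E_p+\mathcal J+\int_I\mathcal M_p\,d\tau+\iint_{|x|\ge2}R^{-p}\lambda\|Tu\|^2,$$
$$\mathcal D[u]=\mathcal E_p(\tau_1)+\iint\|F\|\big(\|Tu\|+R^p\|u'\|+w\|u\|+\|F\|\big).$$

*Proof.* Write $\dot u=Tu$. In the coordinates $(t,x)$,
$$2\langle F,\dot u\rangle=\partial_t\big(\langle\mu\dot u,\dot u\rangle+\|u_x\|^2+w\ell\big)-2\partial_x\langle u_x,\dot u\rangle,\tag{5.1}$$
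$$\begin{aligned}2\langle F,u_x\rangle={}&2\partial_t\langle\mu\dot u,u_x\rangle-\partial_x\big(\langle\mu\dot u,\dot u\rangle+\|u_x\|^2-w\ell\big)\\&+w'\big(\langle m\dot u,\dot u\rangle-\ell\big)-w^2\ell_y,\end{aligned}\tag{5.2}$$
$$\langle F,u\rangle=\partial_t\langle\mu\dot u,u\rangle-\tfrac12\partial_x^2\|u\|^2+\|u_x\|^2+w\ell-\langle\mu\dot u,\dot u\rangle.\tag{5.3}$$

**Step 1: energy.** Consider a Lipschitz graph $t=\bar h(x)$ with $|\bar h'|\le1$, lying in $\{\tau\in I\}$ and equal to level sets of $\tau$ for large $|x|$. Let $f$ be the restriction of $u$ to it. The flux of (5.1) through the graph is
$$\int\big(\langle(\mu-\bar h'^2)\dot u,\dot u\rangle+\|f'\|^2+w\ell[f]\big)dx .$$
It is coercive, by Lemma 4 and $\mu-\bar h'^2\ge w$. The outgoing flux density at $y_\pm$ is $2\|\dot u\|^2$.

Take for the graph either a level set of $\tau$, or a segment $s=\text{const}$ continued on both sides by level sets of $\tau$. This gives
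$$\sup_I\mathcal E_0+\mathcal J+\sum_\pm\int_I\|\dot u\|^2\big|_{y_\pm}d\tau\lesssim\mathcal D.\tag{5.4}$$

**Step 2: trapping.** Let $f=\sinh(Ky)$ with $K=1+3\sup|w_y|$, and let $\tilde f=f'+3fw'$. Multiply (5.2) by $f$ and (5.3) by $\tilde f$, and add. Modulo a divergence, the right side is
$$(2f'+3fw')\|u_x\|^2-fw'\big[\langle(3\mu-m)\dot u,\dot u\rangle+(1-3w)\ell\big]-fw^2\ell_y-\tfrac12\tilde f''\|u\|^2 .$$
Here
$$2f'+3fw'\gtrsim w,\qquad-fw'\approx\hat x^2\lambda w,\qquad3\mu-m\ge1,\qquad1-3w\ge\tfrac12 .$$
Since $\tilde f/w$ is smooth in $y$, we have $|\tilde f''|\lesssim\lambda w$. Also $|fw^2\ell_y|\lesssim\hat x\lambda w\|u\|_{H^1}\|u\|$.

The boundary density on level sets of $\tau$ is $O(e)$. Indeed, in the ends the terms without a factor $w$ combine to $|f|\|u'\|^2$. The boundary density at $y_\pm$ is $O(\|\dot u\|^2)$. By (3.7) and (5.4),
$$\iint w\|u_x\|^2+\hat x^2\lambda w\big(\|\dot u\|^2+\|u\|_{H^1}^2\big)\lesssim\mathcal D+\iint\lambda w\|u\|^2.\tag{5.5}$$

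**Step 3: the ends.** Consider $x\ge2$; the other end is identical after $x\mapsto-x$. For functions $f,\tilde f$ of $x$, (3.5) gives
$$\begin{aligned}2\langle F,fu'+\tilde f\dot u\rangle={}&T\Big(2f\|u'\|^2+2fw\langle m\dot u,u'\rangle+\tilde f\big(w\langle m\dot u,\dot u\rangle+\|u'\|^2+w\ell\big)\Big)\\&+\Big(f\big(w\ell-w\langle m\dot u,\dot u\rangle-\|u'\|^2\big)+2\tilde f\big(\|\dot u\|^2-\langle u',\dot u\rangle\big)\Big)'\\&+f'\|u'\|^2-(fw)'\big(\ell-\langle m\dot u,\dot u\rangle\big)-fw^2\ell_y-2\tilde f'\big(\|\dot u\|^2-\langle u',\dot u\rangle\big).\end{aligned}$$
Take $f=R^p$ and $\tilde f=2R^{p-2}+R^{-p}$ for $x\ge3$, cut off to zero near $x=2$. The expression under $T$ is $2f\|u'\|^2+O(e)$. The expression under the prime tends to zero as $x\to\infty$, because $u'=O(w)$ and $0<p<2$.

Since $m\le2$,
$$4\|\dot u\|^2-\langle m\dot u,\dot u\rangle-4\langle u',\dot u\rangle\ge\|\dot u\|^2-4\|u'\|^2 .$$
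Hence, for $x\ge x_1$ large, the last line of the identity is at least
$$cR^p\lambda\big(\|u'\|^2+w\|\dot u\|^2\big)+cR^{-p}\lambda\|\dot u\|^2+|(R^{p-2})'|\,\ell-CR^pw^2\|u\|_{H^1}^2,\tag{5.6}$$
where $|(R^{p-2})'|\approx R^p\lambda w$. By (3.1) and (3.7), for $0<\nu<1$,
$$\ell\ge\tfrac\nu2\|u\|_{H^1}^2-C(\nu+x^{-1})\|u\|^2 .$$
Integrating $-(R^{p-2})'\|u\|^2$ by parts and using $\sqrt w\le\lambda$ gives the Hardy inequality
$$\int_2^\infty R^p\lambda w\|u\|^2dx\lesssim\int_2^\infty R^p\lambda\|u'\|^2dx+\int_2^3e\,dx .$$
Choose $\nu$ small and then $x_1$ large. The negative terms in (5.6) are absorbed, up to $C\iint_{2\le x\le x_1}e$. That integral is controlled by (5.5).

Steps 1–3 give $\mathcal Q\lesssim\mathcal D+\iint\lambda w\|u\|^2$. Since $R^p\to\infty$ uniformly in $a$, the part of the last integral with $|x|$ large is absorbed by $\mathcal Q$. So, for a fixed $x_0$,
$$\mathcal Q\lesssim\mathcal D+\iint_{|x|\le x_0}\|u\|^2.\tag{5.7}$$

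**Step 4: the compact error.** If $|I|\le2$, use (5.4). Otherwise let $\chi(\tau)$ be a cutoff supported in $I$, equal to $1$ on $[\tau_1+1,\tau_2-1]$, with bounded derivatives. Apply Lemma 6 to the Fourier transform of $\chi u$ in $\tau$, and integrate in $\omega$.

We have $\mathcal M_p[\chi u]\lesssim\mathcal M_p[u]$. On $|x|\le n$, the squared $L^2$ norms of $[P,\chi]u$ and $(1-\chi)u$ over $I$ are at most $C_n\sup_I\mathcal E_0$. By Plancherel and (5.4),
$$\iint_{|x|\le x_0}\|u\|^2\le C\nu\,\mathcal Q+C_\nu\mathcal D .$$
Insert this in (5.7) and take $\nu$ small. ∎

### Higher derivatives

Let $\Lambda=(1-\Delta_{S^2})^{1/2}$, which preserves $\mathcal H$. Put
$$\|u\|_k^2=\sum_{i+j\le k}\|T^i\Lambda^ju\|^2 .$$
Define $e_k$, $\mathcal E_p^k$ and $\mathcal J^k$ by summing over the same operators. Thus $e_k\approx\|u'\|_k^2+w\|u\|_{k+1}^2$. For $k\ge2$ set
$$\mathcal B_p^k=\int_{|x|\ge2}R^p\lambda\,e_k\,dx+\int_{|x|\le2}e_{k-2}\,dx,\qquad\mathcal X_p^k(I)=\sup_I\mathcal E_p^k+\mathcal J^k+\int_I\mathcal B_p^k\,d\tau .$$

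**Proposition 8.** *For regular $u$,*
$$\mathcal X_p^k(I)\lesssim\mathcal E_p^k(\tau_1)+\iint\|F\|_k\big(\|Tu\|_k+R^p\|u'\|_k+w\|u\|_k\big)+\int_{\tau_1-1}^{\tau_2}\!\int\|F\|_k^2\,dx\,d\tau .$$

*Proof.* Call the right side $\mathcal D^k$. Since $T$ commutes with $P$, we have $\mathcal Q[T^iu]\lesssim\mathcal D^k$ for $i\le k$.

*Bounded $x$.* Let $K\Subset K'$ be bounded intervals. The operator $-\partial_x^2+w\mathcal L$ in (3.5) is elliptic. So, on each level set of $\tau$,
$$\begin{aligned}\int_K\|T^iu'\|_{H^{j+1}}^2+\|T^iu\|_{H^{j+2}}^2\lesssim\int_{K'}&\|T^iF\|_{H^j}^2+\|T^{i+2}u\|_{H^j}^2+\|T^{i+1}u'\|_{H^j}^2\\&+\|T^{i+1}u\|_{H^j}^2+\|T^iu\|^2 .\end{aligned}$$
Induction on $j$ gives
$$\int_Ke_k\lesssim\int_{K'}\Big(\sum_{i\le k}e[T^iu]+\|F\|_{k-1}^2\Big).$$
Use this with $k-2$ in place of $k$, and then the case $j=0$ once more. This gives
$$\int_Ke_{k-2}\lesssim\int_{K'}\Big(\sum_{i\le k}\big(\|T^iu\|^2+\|T^iu'\|^2\big)+\|F\|_k^2\Big).$$
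Sobolev's inequality in $\tau$ gives $\sup_I\int\|F\|_{k-1}^2dx\lesssim\mathcal D^k$. Therefore
$$\sup_I\int_{|x|\le2}e_k+\iint_{1\le|x|\le2}e_k+\iint_{|x|\le2}e_{k-2}\lesssim\mathcal D^k.\tag{5.8}$$

*The ends.* Let $\chi(x)$ vanish for $|x|\le1$ and equal $1$ for $|x|\ge2$. We prove by induction on $j$ that $v=\chi T^i\Lambda^ju$ satisfies $\mathcal Q[v]\lesssim\mathcal D^k$ whenever $i+j\le k$. The case $j=0$ is known.

Write $Pv=\chi T^i\Lambda^jF+F_1$. On $1\le|x|\le2$ we have $\|F_1\|^2\lesssim e_k$, so (5.8) controls the contribution of this region to $\mathcal D[v]$. In the ends,
$$F_1=w[\mathcal L_1,\Lambda^j]T^iu+w[m,\Lambda^j]T^{i+2}u .$$
The two commutators have orders $j$ and $j-1$. Hence $\|F_1\|\lesssim\lambda\,e_-^{1/2}$, where
$$e_-=e[T^i\Lambda^{j-1}u]+e[T^{i+1}\Lambda^{j-1}u].$$
By induction, $\iint_{|x|\ge2}R^p\lambda e_-\lesssim\mathcal D^k$. By Cauchy–Schwarz, $F_1$ contributes at most $C(\mathcal D^k\mathcal Q[v])^{1/2}+C\mathcal D^k$ to $\mathcal D[v]$. For the product $\|F_1\|\|Tv\|$ this uses the last term of $\mathcal Q$. Proposition 7 now completes the induction. ∎

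## 6. Decay and the nonlinear estimate

Let $I_0=[-1,1]$ and $I_{\pm n}=\pm[2^{n-1},2^n]$ for $n\ge1$. Put $S_n=2^{|n|}$. We work up to a time $\tau_*$, and intersect each $I_n$ with $(-\infty,\tau_*]$. No constant depends on $\tau_*$. Define
$$\mathcal Z_n^k=\max_pS_n^{-p}\mathcal X_p^k(I_n),\qquad\mathcal W_n^k[F]=\max_pS_n^{1-p}\iint_{I_n}R^p\|F\|_k^2,\qquad\mathcal Y_n^k=\mathcal Z_n^k+\mathcal W_n^k[Pu].$$
With $d_n(\sigma)=S_n^\sigma$ for $n\ge0$ and $d_n(\sigma)=S_n^2$ for $n<0$, set
$$|||u|||_{k,\sigma}^2=\sup_nd_n(\sigma)\mathcal Y_n^k,\qquad[F]_{k,\sigma}^2=\sup_nd_n(\sigma)\mathcal W_n^k[F].$$

On $I_n$, write $S=S_n$ and $\vartheta=1+(R/S)^{2-\delta}$. We have $R\gtrsim\langle x\rangle$, and in the ends $R\gtrsim\operatorname{dist}(s,I_n)$. Consequently
$$\int\vartheta^{-1}dx+\int\sup_\tau\vartheta^{-1}ds\lesssim S,\qquad\iint_{I_n}\vartheta\|F\|_k^2\lesssim S^{\delta-1}\mathcal W_n^k[F].\tag{6.1}$$
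Inside a $ds$ integral, $\sup_\tau$ always means the supremum over the segments $\{s=\text{const},\ |x|\ge2,\ \tau\in I_n\}$.

**Proposition 9.** *For regular $u$, $k\ge6$ and $0\le\sigma<2-\delta$,*
$$|||u|||_{k,0}\lesssim[Pu]_{k,0},\qquad|||u|||_{k-4,\sigma}\lesssim[Pu]_{k,\sigma}.$$

*Proof.* Since $2T=L+\underline L$ in the ends, (6.1) gives
$$\iint_{I\cap I_l}\vartheta^{-1}\|Tu\|_k^2\lesssim S_l\mathcal X_p^k(I).$$
By Cauchy–Schwarz, the part of the middle term in Proposition 8 lying over $I_l$ is therefore $\lesssim(S_l^p\mathcal W_l^k)^{1/2}\mathcal X_p^k(I)^{1/2}$. Hence
$$\mathcal X_p^k(I)^{1/2}\lesssim\mathcal E_p^k(\tau_1)^{1/2}+\sum_{l:\ I_l\cap[\tau_1-1,\tau_2]\ne\emptyset}(S_l^p\mathcal W_l^k)^{1/2}.\tag{6.2}$$
Normalize $[Pu]_{k,\sigma}=1$ and take $\tau_1\ll0$. Summing geometric series gives
$$\mathcal X_p^k(I_n)\lesssim S_n^{p-2}\quad(n\le0),\qquad\mathcal X_p^k(I_n)\lesssim S_n^{p-\sigma}\quad(n\ge0,\ p>\sigma).$$
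This proves the first estimate. It also proves the second for $n\le0$, and for $p=2-\delta$.

Let $(p,p')$ be $(2-\delta,1)$ or $(1,\delta)$. Then $0\le p-1\le p'\le p$ and $R^p\lambda\ge R^{p-1}$. So for $S\ge1$,
$$\mathcal E_{p'}^{k-2}\lesssim S^{p'-p}\big(S\,\mathcal B_p^k+\mathcal E_p^k\big).$$
For $n\ge1$, averaging over $I_{n-1}$ gives $\tau_1\in I_{n-1}$ with $\mathcal E_{p'}^{k-2}(\tau_1)\lesssim S_n^{p'-p}\mathcal X_p^k(I_{n-1})$. Apply (6.2) from this $\tau_1$. Thus the bounds $\mathcal X_p^k(I_n)\lesssim S_n^{p-\sigma}$ imply $\mathcal X_{p'}^{k-2}(I_n)\lesssim S_n^{p'-\sigma}$. Using the two pairs in turn finishes the proof. ∎

**Proposition 10.** *Let $u$ be regular and $22\le k\le34$. If $S_n^{1+\delta}\mathcal Y_n^{22}\le1$, then*
$$\mathcal W_n^k[N(u)]\lesssim S_n^{1+\delta}\,\mathcal Y_n^{22}\,\mathcal Z_n^k .$$

*Proof.* Drop the index $n$, and write $\mathcal Y=\mathcal Y^{22}$ and $F=Pu$. We first prove four bounds on $I$:
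$$\sup\|u\|_k^2\lesssim S^{1+\delta}\mathcal Z^k,\tag{6.3}$$
$$\int_I\sup_{|x|\ge2}\|\underline Lu\|_{19}^2\,d\tau\lesssim S^\delta\mathcal Y,\tag{6.4}$$
$$\int\sup_\tau R^p\|Lu\|_{19}^2\,ds\lesssim S^p\mathcal Y,\tag{6.5}$$
$$\int_I\sup_xR^pw\|\mathbf u\|_{19}^2\,d\tau\lesssim S^p\mathcal Y.\tag{6.6}$$

For (6.3), integrate $u'$ outward from $|x|\le1$ and use
$$\Big(\int\|u'\|_k\,dx\Big)^2\lesssim S\int\vartheta\|u'\|_k^2\,dx\lesssim S^{1+\delta}\mathcal Z^k .$$

In the ends, (3.6) gives
$$\|L\underline Lu\|_{19}\lesssim\lambda e_{20}^{1/2}+\|F\|_{19}.\tag{6.7}$$
For (6.4), integrate this in $x$ outward from $2\le|x|\le3$. Since $\int R^{-\delta}\lambda\,dx\lesssim1$,
$$\sup_{|x|\ge2}\|\underline Lu\|_{19}^2\lesssim\mathcal B_\delta^{20}+S\int\vartheta\|F\|_{19}^2dx .$$
Now integrate in $\tau$ and use (6.1).

For (6.5), use $\underline LR<0$ and (6.7) to get
$$\underline L\big(R^p\|Lu\|_{19}^2\big)\le CR^p\big(\lambda e_{20}+\|Lu\|_{19}\|F\|_{19}\big).$$
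Each segment $s=\text{const}$ starts on $\tau=\inf I$. Integrating along the segments and then in $s$ bounds the left side of (6.5) by a multiple of
$$\mathcal X_p^{20}+(S\mathcal X_p^{19})^{1/2}(S^{p-1}\mathcal W^{19})^{1/2}\lesssim S^p\mathcal Y .$$

For (6.6) on $|x|\le2$, express $u''$ by (3.5). Sobolev's inequality in $x$ then gives
$$\sup_{|x|\le2}\|\mathbf u\|_{19}^2\lesssim\int_{|x|\le2}(e_{20}+\|F\|_{19}^2)\,dx\lesssim\mathcal B_p^{22}+\int\|F\|_{19}^2dx .$$
In the ends, $R^pw\|u\|_{20}^2$ vanishes at infinity and its derivative is $O(R^p\lambda e_{20})$. So it is $O(\mathcal B_p^{20})$. The remaining component of $\mathbf u$ is $u_x=\pm(Tu-\underline Lu)$, which is covered by (6.4) because $R^pw\le1$.

We now estimate $N$. By (6.3), $\|u\|_{22}\lesssim1$. When at most $34$ derivatives $T,\Omega$ fall on a product, at most one factor receives more than $17$. Since $H^2(S^2)\subset L^\infty$,
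$$\|\Gamma(u)[f_1,f_2]\|_k\lesssim\|f_1\|_k\|f_2\|_{19}+\|f_1\|_{19}\|f_2\|_k+\|u\|_k\|f_1\|_{19}\|f_2\|_{19},$$
and likewise for $Q$. Take $f_1=Lu$ and $f_2=\underline Lu$. Apply (6.4) to the first term, (6.5) to the second, and (6.3) with (6.4) to the third:
$$\iint_{|x|\ge2}R^p\|\Gamma[Lu,\underline Lu]\|_k^2\lesssim\sup_I\mathcal E_p^k\cdot S^\delta\mathcal Y+\mathcal J^k\cdot S^p\mathcal Y+S^{1+\delta}\mathcal Z^k\cdot\sup_I\mathcal E_p^{19}\cdot S^\delta\mathcal Y .$$
This is $\lesssim S^{p+\delta}\mathcal Y\mathcal Z^k$.

On $|x|\le2$ the $\Gamma$ terms can be included in $Q$. Since $w\|\mathbf u\|_k^2\lesssim e_k$, (6.3) and (6.6) give
$$\iint R^pw^2\|Q[\mathbf u,\mathbf u]\|_k^2\lesssim S^p\mathcal Y\,\sup_I\big(\mathcal E_\delta^k+S^{1+\delta}\mathcal Z^k\mathcal E_\delta^{19}\big)\lesssim S^{p+\delta}\mathcal Y\mathcal Z^k .$$
Multiply by $S^{1-p}$. ∎

## 7. Global existence and proof of (i), (ii)

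### Reduction to a forced problem

It suffices to treat data that vanish for large $r$, with bounds independent of the support. General data can be cut off at radii tending to infinity, which increases $\varepsilon$ by at most a fixed factor. By finite speed of propagation, the resulting solutions eventually agree on each compact set.

In terms of $T,\partial_r,r^{-1}\Omega$, the equation is uniformly hyperbolic with respect to $t_*$ and has bounded coefficients. Apply the local energy estimate with weight $r^3$, commuted with $T,\partial_r,\Omega$. It gives a solution $v$ on $0\le t_*\le1$, vanishing for large $r$, with
$$\sup_{0\le t_*\le1}\ \sum_{j\le34}\int r^3\big\|\partial_r^j(v,Tv,\partial_rv,r^{-1}\Omega v)\big\|_{34-j}^2\,dr\lesssim\varepsilon^2.\tag{7.1}$$
On this slab $\langle\tau\rangle\approx r$, so (i) and (ii) hold there.

Let $\chi(t_*)$ equal $0$ for $t_*\le1/3$ and $1$ for $t_*\ge2/3$. Put $G=P(\chi v)-N(\chi v)$, extended by zero. Then $G/w$ is regular. On its support, $|G/w|\lesssim\varepsilon$ for $x\le0$, and $R\approx r\approx\langle\tau\rangle$ for $x\ge0$. From (7.1),
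$$\mathcal W_n^{34}[G]\lesssim\varepsilon^2S_n^{-2}.\tag{7.2}$$

Let $u$ be the maximal regular solution of $Pu=N(u)+G$. By uniqueness, it takes values in $\mathcal H_{\mathbb R}$ and equals $\chi v$ for $t_*\le1$. It therefore continues $v$.

### The bootstrap

Let $\sigma=2-2\delta$. Assume $|||u|||_{22,\sigma}\le\varepsilon_1$ up to time $\tau_*$, where $\varepsilon_1$ is a small constant. Then
$$S_n^{1+\delta}\mathcal Y_n^{22}\le\varepsilon_1^2S_n^{-1+3\delta}\le\varepsilon_1^2S_n^{-\sigma/3}.$$
Proposition 10 and (7.2) give, for $22\le k\le34$ and $0\le\sigma'\le2\sigma/3$,
$$[Pu]_{k,\sigma'+\sigma/3}\lesssim\varepsilon+\varepsilon_1|||u|||_{k,\sigma'}.$$
All these norms are finite because $u$ is regular. For small $\varepsilon_1$, the first estimate of Proposition 9 gives $|||u|||_{34,0}\lesssim\varepsilon$. The second then gives, in turn,
$$|||u|||_{30,\sigma/3}\lesssim\varepsilon,\qquad|||u|||_{26,2\sigma/3}\lesssim\varepsilon,\qquad|||u|||_{22,\sigma}\le C\varepsilon.\tag{7.3}$$

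As a function of $\tau_*$, the last norm vanishes for $\tau_*\ll0$. It is continuous, except that it may jump by a factor at most $4$ when a new interval $I_n$ begins. If $C\varepsilon_0\le\varepsilon_1/10$, then (7.3) holds on the whole interval of existence.

### Continuation

By (7.3) and (6.3),
$$\mathcal E_\delta^{22}\lesssim\varepsilon^2\langle\tau\rangle^{-2+3\delta},\qquad\|u\|_{22}\lesssim\varepsilon\langle\tau\rangle^{-1/2+2\delta}.\tag{7.4}$$
By (6.4), (6.6) and Sobolev's inequality in $\tau$,
$$\sup_{|x|\ge2}|\underline Lu|+\sup_{|x|\le2}|\mathbf u|\lesssim\varepsilon\langle\tau\rangle^{-1+2\delta}.\tag{7.5}$$
By (6.4) and Cauchy–Schwarz,
$$\int_{I_n}\sup_{|x|\ge2}|\underline Lu|\,d\tau\lesssim\varepsilon S_n^{-1/2+2\delta}.\tag{7.6}$$
In particular $\mathbf u$ is bounded.

It remains to bound $\zeta=w^{-1}Lu=\pm\partial_yu$ in the ends. By (3.6),
$$\underline L\zeta+|w_y|\zeta=-\Gamma[\zeta,\underline Lu]+Q[\mathbf u,\mathbf u]-(mT^2+\mathcal L)u+G/w.\tag{7.7}$$
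Followed backward, integral curves of $\underline L$ stay in the end and reach the region where $u=0$. The coefficient of $\zeta$ on the right is integrable in $\tau$ by (7.6), and the other terms are bounded. By Grönwall's inequality, $\zeta$ is bounded on finite time intervals. Hence the solution is global, and (7.4) proves (i).

The same argument gives
$$|\partial_yu|\lesssim\varepsilon\langle\tau\rangle^{1/2+2\delta}\qquad(x\le-2).\tag{7.8}$$

### Proof of (ii)

Integration in $x$ gives $\|u\|_{22}^2\lesssim\langle x\rangle\mathcal E_\delta^{22}$. So on any region where $x$ is bounded below, (7.4) and (7.5) yield
$$r^{-1}|\mathbf u|\lesssim\varepsilon\min\big(r^{-1},\,r^{-1/2}\langle\tau\rangle^{-1+2\delta}\big)\lesssim\varepsilon(1+t_*)^{-1+2\delta},$$
since $1+t_*\lesssim r+\langle\tau\rangle$. This covers $r\ge r_++c$, uniformly in $a$.

Now let $|a|<1$. Then $|w_y|\ge c_a>0$ on $x\le-2$, so $R$ grows exponentially there and $\int_{-\infty}^0R^{-\delta}dx\le C_a$. Hence
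$$\sup_{x\le0}\|u\|_{22}^2\le C_a\mathcal E_\delta^{22}.$$
On $x\le-2$, the last three terms of (7.7) are therefore at most $C_a\varepsilon\langle\tau\rangle^{-1+2\delta}$. The damping $|w_y|\ge c_a$ gives the same bound for $\zeta$. This proves (ii). ∎

**Remark.** Sections 4–7 use only the structure stated in Proposition 3. They therefore also give global existence, (i) and (ii) for small axisymmetric solutions of any system $\Box_g\phi^i=\Gamma^i_{jk}(\phi)\,g^{-1}(d\phi^j,d\phi^k)$ on Kerr with $|a|\le1$. One takes $u=\varrho\phi$ and $\mathcal L=-\Delta_{S^2}+V$.

## 8. The extremal horizon: proof of (iii)

Let $|a|=1$. On the horizon $r=1$,
$$A=\frac{4\sin^2\theta}{1+\cos^2\theta},\qquad B=-\frac{8a\cos\theta}{1+\cos^2\theta},\qquad A^2+B^2=16 .$$
So the horizon is mapped into a geodesic of the hyperbolic plane. We use translation along this geodesic to build a nonlinear version of the Aretakis charge.

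With $z=Y+\mathrm iX$, the Killing field $(z^2-16)\partial_z$ gives the Noether current
$$\kappa=\frac{2XY\,dX+(Y^2-X^2-16)\,dY}{X^2},\qquad\operatorname{div}_g\kappa=0 .$$
Put $\Theta=e^{-\phi}(X^2+Y^2-16)/X$. Direct computation gives
$$\kappa=2Y(\alpha+d\phi)+(\Theta-2A)(\beta+\eta),\qquad d\kappa=-2\Theta\,(\alpha+d\phi)\wedge(\beta+\eta).$$
On the horizon,
$$\Theta=e^{-2\phi}\big(A(e^{2\phi}-1)+2B\psi+A\psi^2\big)=O(|\xi|).$$
Hence, there, in the coordinates $(\tau,r,\theta)$,
$$\kappa_\tau=2T(B\phi-A\psi)+O(|\xi||T\xi|),\qquad|\partial_r\kappa_\tau-T\kappa_r|\lesssim|\xi||T\xi|(1+|\partial_r\xi|).\tag{8.1}$$

Near the horizon the conservation law reads
$$T(\varrho^2\kappa_r-m\kappa_\tau)+\partial_r(\varrho^2\kappa_\tau+\Delta\kappa_r)+\frac1{\sin\theta}\partial_\theta(\sin\theta\,\kappa_\theta)=0 .$$
At $r=1$ we have $\Delta=\partial_r\Delta=0$ and $\varrho^2=\partial_r\varrho^2=2$. At both poles $\sin\theta\,\kappa_\theta\to4B\cos\theta=-16a$, so the last term integrates to zero over $S^2$.

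Let $\mathring\kappa$ be the current for $\xi=0$, and define
$$H(\tau)=\int_{S^2}\Big(4(\kappa_r-\mathring\kappa_r)-m\kappa_\tau+4(B\phi-A\psi)\Big)\Big|_{r=1}.$$
By (8.1),
$$\Big|\frac{dH}{d\tau}\Big|\lesssim\sup_{S^2}|\xi||T\xi|(1+|\partial_r\xi|).$$
On the horizon $Lu=0$, so $2Tu=\underline Lu$. By (7.4), (7.6) and (7.8), for $n\ge1$,
$$\int_{I_n}\Big|\frac{dH}{d\tau}\Big|d\tau\lesssim\varepsilon S_n^{-1/2+2\delta}\cdot\varepsilon S_n^{-1/2+2\delta}\cdot S_n^{1/2+2\delta}=\varepsilon^2S_n^{-1/2+6\delta}.$$
This is summable because $\delta\le1/20$. On $0\le\tau\le1$ use (7.1). Thus $|H(\tau)-H(0)|\lesssim\varepsilon^2$ for all $\tau\ge0$.

Taylor expansion gives $H(0)=H_1+O(\varepsilon^2)$, where $H_1$ is a bounded linear functional of the data. It is nonzero: if $\xi=T\xi=0$ on the initial horizon sphere, then
$$H_1=8\int_{S^2}(B\,\partial_r\phi-A\,\partial_r\psi).$$
Finally, (i) gives $|H(\tau)|\le C_2\sup_{S^2}|\partial_r\xi|+o(1)$ as $\tau\to\infty$. Part (iii) follows with $H_0=H_1/C_2$. This completes the proof of Theorem 1. ∎
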